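# Nearly Most Powerful Polygenic Signal Detection in Polynomial Time under Arbitrary Linkage Disequilibrium

Claude

*Autonomous unpublished manuscript*

## Abstract

We study global tests of association between a Gaussian trait and many correlated variants with random effects. The most powerful test uses a Bayes factor that integrates over all the effects. We show that its power can be approached efficiently for every design matrix and all independent effect distributions. With known noise variance, a randomized test of exact level comes within $\varepsilon$ of the Neyman–Pearson power in time polynomial in the sample size, the number of variants and $1/\varepsilon$. Polygenic detection in this model therefore has no statistical–computational gap, whatever the linkage disequilibrium. The result extends to dependent effects of bounded memory, to optimal adaptation over a list of alternatives, and to unknown variance when half the degrees of freedom are residual. The test combines a particle filter with nested sample splitting. The polynomial has large degree, and the contribution is theoretical.

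*Keywords*: Adaptive test; Bayes factor; Computational complexity; Particle filter; Polygenic signal; Sample splitting.

## 1 Introduction

A set of genetic variants may affect a trait even though no single variant is significant. The best way to pool the evidence depends on the distribution of the effects and on the correlation between variants, known as linkage disequilibrium. Goeman et al. (2006) derived a quadratic test that is locally optimal for small random effects. Wu et al. (2019) combined several powers of the score statistics to cover sparse alternatives as well. Zhao and Sun (2020) learned weights and selected variants on one part of the sample, tested on the other, and repeated the split for stability. These studies leave open how much power such procedures give up, and whether any efficient procedure gives up none.

Optimality theory addresses this question for special designs. Ingster (1997) and Donoho and Jin (2004) found the sparse detection boundary for independent statistics. Hall and Jin (2010) treated decaying correlations, Ingster et al. (2010) and Arias-Castro et al. (2011) treated independent or weakly correlated predictors, and Kotekal and Gao (2021) obtained rates under equicorrelation and related structures. These results concern asymptotic boundaries or rates, and each uses the structure of the design.

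For an arbitrary design and a given effect distribution, the Neyman–Pearson lemma identifies the best test, and the obstacle is computation. Guarantees for spike-and-slab posteriors, such as those of Kumar et al. (2025), impose conditions on the design. In related Gaussian problems, efficient tests are believed to fall well short of the optimum (Ma and Wu, 2015). Moitra and Wein (2023) and Nagda and Wein (2026) study the best error rates open to efficient tests under hardness conjectures.

We prove that polygenic detection has no such barrier. A polynomial-time test matches the optimal power curve in finite samples, with no condition on the design and no sparsity, symmetry or moment condition on the effects. To our knowledge this is new even for independent two-point effects. The proof has two parts. First, the Bayes factor can be approximated on typical data *whenever it is not large*, because a moderate Bayes factor forces the effects to interact weakly. Second, a large Bayes factor can be *certified without being computed*, because along a fine sequence of nested subsamples it passes through values that are decisive and still moderate.

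Several ingredients are borrowed. The filter is an auxiliary particle filter (Pitt and Shephard, 1999; Del Moral, 2004). The principle that polynomially crude approximations can be refined to accurate ones is due to Sinclair and Jerrum (1989). Golowich et al. (2026) give particle filter guarantees of this kind, assuming an adequate guiding function. Our main task is to construct such a function for every design. We split Gaussian data as in Rasines and Young (2023) and Neufeld et al. (2024).

Section 2 describes the test and states the theorems. Section 3 applies them to standard genetic models, and Section 4 discusses their limits. Complete proofs follow in the Supplementary Material.

## 2 Methods

### 2.1 Notation

Let $G\in\mathbb R^{n\times J}$ be a known matrix with columns $G_1,\dots,G_J$. We observe
$$Y=S+Z,\qquad S=G\beta,\qquad Z\sim N(0,I_n),\tag{1}$$
with $\beta$ independent of $Z$, and we test $H_0:\beta=0$ against $H_1:\beta\sim\Pi$. Probabilities and expectations under the two hypotheses are $P_0,E_0$ and $P_1,E_1$. They include any randomness used by the test.

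Write $\gamma$ for the law of $Z$ and $\varphi$ for its density. For a random vector $U$, let $f_U(y)=E\varphi(y-U)$, and put $f=f_S$. We write $a\wedge b=\min(a,b)$. The letter $C$ denotes absolute constants.

The prior $\Pi$ is supplied as a *simulator*. This is a Markov chain $X_0,X_1,\dots,X_J$ on standard Borel spaces, with $X_0$ fixed and $\beta_j$ a known function of $X_j$. One call draws $X_j$ given $X_{j-1}$. For independent effects we take $X_j=\beta_j$. The past and future parts of the signal are
$$V_j=\sum_{k\le j}\beta_kG_k,\qquad U_j=\sum_{k>j}\beta_kG_k .$$
Running time counts real arithmetic operations, elementary functions, comparisons, uniform and Gaussian draws, and simulator calls.

### 2.2 The classical likelihood ratio test

The most powerful test rejects for large values of the Bayes factor
$$L=L(Y)=\frac{f(Y)}{\varphi(Y)}=\int\exp\{\langle Gb,Y\rangle-\|Gb\|^2/2\}\,\Pi(db).$$
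For two-point effects this is a sum of $2^J$ terms. Averaging over draws from the prior does not help. A dense signal with $\|S\|^2$ of order $\sqrt n$ can be barely detectable, yet its Bayes factor is carried by an exponentially small fraction of the draws.

### 2.3 A procedure based on nested sample splitting

**The filter.** Fix an integer $K\ge2$, and put $m=K^{102}$ and $N=K^{3710}$. For $0\le j<J$ and $1\le l\le m$, let the *anchor* $a_{jl}$ be the average of 32 independently simulated copies of $U_j$.

The filter carries $N$ particles. Particle $i$ has a simulator state, a partial signal $V^i$ and a weight $w_i$. Initially these are $X_0$, $0$ and $1/N$. At step $j=1,\dots,J$, compute
$$\hat z_l=\sum_{i}w_i\,\varphi(Y-V^i-a_{j-1,l}),\qquad g_i=\frac1m\sum_{l=1}^m\frac{\varphi(Y-V^i-a_{j-1,l})}{\hat z_l},\tag{2}$$
so that $\sum_iw_ig_i=1$. Then generate $N$ new particles independently. For each one, choose parent $i$ with probability $w_ig_i$, advance its state by one call, add $\beta_jG_j$ to its signal, and assign the weight $1/(Ng_i)$. After step $J$, return
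$$\hat L=\sum_iw_i\,\varphi(Y-V^i)/\varphi(Y).$$

**The splits.** Given an accuracy parameter $M\ge2$, put $\theta=1/(8M)$ and $T=\lceil4nM/\theta\rceil$. Draw independent $\xi_1,\dots,\xi_T\sim\gamma$, with average $\bar\xi$, and set
$$D_t=Y/\sqrt T+\xi_t-\bar\xi,\qquad Y_t=(D_1+\dots+D_t)/\sqrt t .$$
Given $S$, the $D_t$ are independent $N(S/\sqrt T,I_n)$ vectors. Thus $Y_t$ follows (1) with design $\sqrt{t/T}\,G$. It acts as a subsample holding a fraction $t/T$ of the information, and $Y_T=Y$. Let $\hat L_t$ be the output of the filter for $Y_t$ and this design. The test statistic is
$$\hat E=M\wedge\Big\{(1-2\theta)\hat L_T+\frac\theta T\sum_{t=1}^T\hat L_t+\theta\frac{\|Y\|^2}{n}\Big\}.\tag{3}$$

**The p-value.** Following Dwass (1957), compute (3) independently on $B$ simulated null data sets. Let $\hat p$ be the rank of the observed statistic from the top, divided by $B+1$. Ties are broken by independent uniform variables.

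### 2.4 Finite-sample properties

For random elements $A$ and $A'$, let $\rho$ be the density of their joint law with respect to the product of the marginals. Put $\mathcal D(A,A')=E\rho(A,A')$, or infinity if there is no such density. This is one plus the chi-square mutual information. It cannot increase when either argument is passed through a Markov kernel. In particular, it is at most $W$ if $A$ and $A'$ are conditionally independent given a variable with $W$ values.

**Assumption 1** (Memory). $\mathcal D\{X_j,(\beta_{j+1},\dots,\beta_J)\}\le W$ for every $j$.

Independent effects, with arbitrary and possibly different laws, satisfy Assumption 1 with $W=1$. In the procedure we take
$$K=\big\lceil\max\{W,\ M(2T/\theta)^3,\ 112JT/\theta\}\big\rceil.\tag{4}$$

**Theorem 1.** *Let $G$ be arbitrary and let Assumption 1 hold. The statistic $\hat E$ is computed in time $(nJWM)^C$ and satisfies*
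$$E_0\hat E\le1,\qquad E_1\Big|\frac{\hat E}{L\wedge M}-1\Big|\le\frac1M.\tag{5}$$

Theorem 1 gives stability. Although $\hat E$ uses random splits, it concentrates around the fixed function $L\wedge M$ of the data. The next theorem is our main result.

**Theorem 2.** *Let $G$ be arbitrary, let Assumption 1 hold, and let $0<\varepsilon\le1/2$. Take $M=8/\varepsilon$ and $B=\lceil256/\varepsilon^4\rceil$. Then $\hat p$ is computed in time $(nJW/\varepsilon)^C$, and $P_0(\hat p\le\alpha)\le\alpha$ for all $\alpha\in(0,1)$. For every $\alpha\in[\varepsilon,1)$,*
$$P_1(\hat p\le\alpha)\ \ge\ \sup_{\psi:\,E_0\psi\le\alpha}E_1\psi-\varepsilon,$$
*where the supremum is over all randomized tests, regardless of computational cost.*

When the effect distribution is unknown, some loss of power may be unavoidable. Requiring efficient computation adds at most $\varepsilon$ to that loss.

**Theorem 3.** *Let $\Pi_1,\dots,\Pi_d$ satisfy Assumption 1, let $\eta_1,\dots,\eta_d\in[0,1]$ be given, and let $0<\varepsilon\le1/2$ and $\alpha\in[\varepsilon,1)$. There is a level-$\alpha$ test $\hat\psi$, running in time $(nJWd/\varepsilon)^C$, with*
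$$\min_k(E_{\Pi_k}\hat\psi-\eta_k)\ \ge\ \sup_{\psi:\,E_0\psi\le\alpha}\ \min_k(E_{\Pi_k}\psi-\eta_k)-\varepsilon .$$

Taking $\eta_k=0$ gives a nearly maximin test. Taking $\eta_k$ to be the optimal power against $\Pi_k$ gives nearly the smallest possible shortfall from an oracle that knows $k$. By Theorem 2, these optimal powers can themselves be estimated efficiently by simulation.

The noise variance need not be known if there are enough residual degrees of freedom. Suppose we observe $\sigma Y$ with $\sigma>0$ unknown, so that effects are measured in units of $\sigma$. Scale-invariant tests depend only on $\Theta=Y/\|Y\|$. Let $L^\circ$ be the likelihood ratio of $\Theta$.

**Theorem 4.** *Let Assumption 1 hold, with $\operatorname{rank}(G)\le n/2$ and $n\ge C\log M$. There is a statistic with values in $[0,M]$, computed from $\Theta$ in time $(nJWM)^C$, that satisfies (5) with $L^\circ$ in place of $L$. Hence, if $n\ge C\log(1/\varepsilon)$, Theorems 2 and 3 hold within the class of scale-invariant tests.*

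Finally, the polynomial dependence on memory cannot be removed.

**Theorem 5.** *Fix $\alpha\in(0,1)$ and let the integer $W$ tend to infinity. There are designs with $n=J=\lceil\log^3W\rceil$, and families of priors satisfying Assumption 1, over which the optimal power tends uniformly to one. Any level-$\alpha$ procedure that learns the prior only through $o(W)$ simulator calls has power at most $\alpha+o(1)$ against some member of the family.*

## 3 Applications

### 3.1 Individual-level data and summary statistics

Fixed covariates can be removed by projection, and a known residual covariance by whitening. Both operations lead back to (1). Summary statistics $z\sim N(\Sigma\beta,\Sigma)$, with a known linkage disequilibrium matrix $\Sigma$, are equivalent to (1) with $G=\Sigma^{1/2}$. Here $\Sigma$ may be singular. The model $N(\beta,\Sigma)$ of Hall and Jin (2010) corresponds to $G=\Sigma^{-1/2}$.

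In each case, take $\varepsilon=1/J$ in Theorem 2. At every level $\alpha\ge1/J$, the resulting test is within $1/J$ of the power of any valid competitor. This includes correctly calibrated quadratic, maximum, higher criticism and repeated-splitting tests. As $J\to\infty$, the test attains the exact detection boundary for $\Pi$ and the optimal power on that boundary, even where no formula for either is known.

### 3.2 Genetic architectures

The following priors all give polynomial running time.

* **Independent effects.** These have $W=1$. They include spike-and-slab, heavy-tailed, one-signed and annotation-dependent effects.
* **Exactly $k$ causal variants.** Suppose the positions are uniform and the nonzero effects are independent. Conditioning on the number placed so far gives $W\le k+1$.
* **Clustered effects.** A hidden Markov model with $q$ states along the genome has $W\le q$.
* **Hierarchical mixtures.** Suppose effects come from a fixed number $q$ of given laws, with proportions drawn from any hyperprior. Conditioning on the class counts of the remaining variants gives $W\le(J+1)^{q-1}$.

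## 4 Discussion

Sample splitting is usually introduced to obtain a valid test, at some cost in power. Here its role is computational. It weakens a strong signal until the Bayes factor can be evaluated, while borderline cases are decided on the full sample.

The exponents in our proofs are in the thousands. The theorems rule out a complexity barrier, but they do not supply practical tuning, and we have not studied the procedure numerically. The p-value is valid for any $m$, $N$, $T$ and $B$, so smaller values can be tried without risk to the level.

We treat the Gaussian model exactly and make no finite-sample claim for binary traits. Unknown variance without residual degrees of freedom is also outside our results. The answer may differ there: Bandeira et al. (2022) give low-degree evidence of a gap in sparse regression when the null and alternative have the same total variance. Lastly, power is averaged over random effects. We make no claim about the worst fixed sparse vector.

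## Supplementary Material

We use two elementary facts repeatedly. If $Y$ has density $L$ with respect to $\gamma$, then for every Borel set $A$,
$$P\{L(Y)\le K,\ Y\in A\}\le K\gamma(A).\tag{S1}$$
If $p$ is the density of $Y$ and $q$ is any probability density, then Markov's inequality gives
$$P\{q(Y)>Kp(Y)\}\le1/K.\tag{S2}$$
The second fact also holds for conditional densities. In Sections S1–S4, $K\ge2$ is an integer.

### S1 A moderate Bayes factor forces small overlaps

The first lemma is a converse to the second moment method, in the spirit of Shamov's (2016) results on randomized shifts. We include a proof and claim no priority for it.

**Lemma 1.** *Let $S$ be any random vector independent of $Z$, let $Y=S+Z$ and $L=f_S/\varphi$, and let $S'$ be an independent copy of $S$. There is a bounded Borel set $\Gamma$ with*
$$P\{L(Y)\le K,\ S\notin\Gamma\}\le3/K,\qquad E\big[e^{|\langle S,S'\rangle|/4};\ S,S'\in\Gamma\big]\le K^4.$$

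*Proof.* The function $\Lambda(y)=E[\cosh(\langle S,y\rangle/2)e^{-\|S\|^2/8}]$ is even and convex, with $\gamma$-mean one. Hence $A=\{\Lambda\le K^2\}$ is symmetric and convex, and $\gamma(A^c)\le K^{-2}$. A convolution of log-concave functions is log-concave (Prékopa, 1973), so
$$\Gamma_0=\{s:P(s+Z\in A)\ge1/K\}$$
is also symmetric and convex.

By (S1), $P\{L(Y)\le K,\ Y\notin A\}\le1/K$. By definition, $P(Y\in A,\ S\notin\Gamma_0)\le1/K$. Let $\Gamma$ be the intersection of $\Gamma_0$ with a ball that contains $S$ with probability at least $1-1/K$. The first claim follows.

Let $\sigma,\sigma'$ be independent random signs. Completing the square gives
$$K^2\ge\int_A\Lambda^2\,d\gamma=E\Big[e^{\sigma\sigma'\langle S,S'\rangle/4}\,\gamma\big(A-\tfrac12(\sigma S+\sigma'S')\big)\Big].$$
If $S,S'\in\Gamma$, then $\frac12(\sigma S+\sigma'S')\in\Gamma_0$. Therefore $E[\cosh(\langle S,S'\rangle/4);\ S,S'\in\Gamma]\le K^3$. Now use $e^{|x|}\le2\cosh x$. ∎

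### S2 Simulated anchors can replace the future signal

The next lemma is the core of the proof. It compares the likelihood of a partial signal $V$ with the likelihood obtained when the remaining signal $U$ is replaced by a simulated vector. It allows $U$ and $V$ to be very large and to cancel each other.

**Lemma 2.** *Let $U,V,Z$ be independent, and put $Y=U+V+Z$ and $L=f_{U+V}/\varphi$. Independently draw $K^{34}$ vectors $a_l$, each the average of 32 independent copies of $U$. Define*
$$R(a)=\frac{f_U(Y-V)\,f_V(Y-a)}{\varphi(Y)\,\varphi(Y-V-a)}.$$
*Then $P\{L(Y)\le K,\ \min_lR(a_l)>K^{1163}\}\le14/K$.*

*Proof.* **Step 1: a coupling.** Let $\mu,\nu$ be the laws of $U,V$, and take $\Gamma$ from Lemma 1 for $S=U+V$. Put
$$b_1(u)=\nu\{v:u+v\in\Gamma\},\qquad b_2(v)=\mu\{u:u+v\in\Gamma\}.$$
When $b_2(v)>0$, let $\mu_v$ be $\mu$ conditioned on $u+v\in\Gamma$. Its mean $c(v)$ exists because $\Gamma$ is bounded.

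On the event $U+V\in\Gamma$, draw $\tilde V$ from $\nu$ conditioned on $U+\tilde V\in\Gamma$. Then draw $U^1,\dots,U^{32}$ independently from $\mu_{\tilde V}$. Let $Q$ be the resulting measure, which has mass $P(S\in\Gamma)\le1$. With respect to $\mu\otimes\nu\otimes\gamma\otimes\nu\otimes\mu^{32}$, its density is
$$1_\Gamma(u+v)\ \frac{1_\Gamma(u+\tilde v)}{b_1(u)}\ \prod_{i=1}^{32}\frac{1_\Gamma(u^i+\tilde v)}{b_2(\tilde v)}.\tag{S3}$$
Integrating (S3) shows that each of the pairs $(U,V)$, $(U,\tilde V)$ and $(U^i,\tilde V)$ has $Q$-law $1_\Gamma(u+v)\,\mu(du)\,\nu(dv)$. In particular, $Q\{b_1(U)<1/K\}$ and $Q\{b_2(\tilde V)<1/K\}$ are each at most $1/K$. Define
$$\Omega=\{L(Y)\le K,\ b_1(U)\ge1/K,\ b_2(\tilde V)\ge1/K\}.$$
By (S3) and (S1), the restriction of $Q$ to $\Omega$ has the following properties.

* (a) The law of $(U,V,Z,\tilde V)$ is at most $K\,\mu\otimes\nu\otimes\gamma\otimes\nu$.
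* (b) The law of $(Y,\tilde V,U^1,\dots,U^{32})$ is at most $K^2\,\gamma(dy)\,\nu(d\tilde v)\,\mu_{\tilde v}^{32}$.
* (c) The density (S3) is at most $K^{33}$.

**Step 2: an identity.** Put
$$a=\tfrac1{32}\textstyle\sum_iU^i,\qquad c=c(\tilde V),\qquad \Delta=a-c,\qquad x=V+c,\qquad D=U-a,$$
and
$$\ell_U(y)=\frac{f_U(y+c)}{\varphi(y)},\qquad \ell_V(y)=\frac{f_V(y-c)}{\varphi(y)},\qquad \tau=\frac{\varphi(Z+x)\,f_U(U+Z)}{\varphi(Z)\,f_U(U+Z+x)}.$$
We have $Y+c=U+Z+x$, $Y-\Delta=Z+D+x$ and $Y-V-a=Z+D$. Substitution gives
$$R(a)=\tau\,\ell_U(Y)\,\ell_V(Y-\Delta)\,\frac{\varphi(Z)\varphi(Z+D+x)}{\varphi(Z+x)\varphi(Z+D)}=\tau\,\ell_U(Y)\,\ell_V(Y-\Delta)\,e^{-\langle D,x\rangle}.\tag{S4}$$

**Step 3: the first two factors.** For fixed $x$ and $(U,Z)\sim\mu\otimes\gamma$,
$$E\tau=\iint\varphi(y+x-u)\frac{f_U(y)}{f_U(y+x)}\,\mu(du)\,dy=1.$$
For fixed $c$, both $\ell_U$ and $\ell_V$ have $\gamma$-mean one. Properties (a) and (b) give
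$$Q(\Omega,\ \tau>K^2)\le1/K,\qquad Q\{\Omega,\ \ell_U(Y)>K^3\}\le1/K.\tag{S5}$$

**Step 4: the third factor.** Write $I=\langle u_1-u_2,u_3-u_4\rangle$, and set
$$\omega(v)=\int e^{I/32}\,d\mu_v^4,\qquad \kappa(u,u')=\nu\{v:u+v\in\Gamma,\ u'+v\in\Gamma\}.$$
The $\nu$-probability that all four points $u_i+v$ lie in $\Gamma$ is at most $\{\kappa(u_1,u_2)\kappa(u_3,u_4)\}^{1/2}$. By the Cauchy–Schwarz inequality,
$$\int b_2^4\,\omega\,d\nu\le\Big\{\int e^{I/16}\kappa(u_1,u_2)\kappa(u_3,u_4)\,d\mu^4\Big\}^{1/2}\le K^2.$$
For the last bound, write the two factors $\kappa$ as integrals over independent $v,v'\sim\nu$, and expand
$$I=\langle(u_1+v)-(u_2+v),\ (u_3+v')-(u_4+v')\rangle.$$
By convexity, $e^{I/16}$ is at most the average of the four terms $e^{|\langle u_i+v,u_k+v'\rangle|/4}$. Lemma 1 bounds each resulting integral by $K^4$.

The $Q$-law of $\tilde V$ is $b_2\,d\nu$, and $b_2\le K^3b_2^4$ on $\Omega$. Hence
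$$Q\{\Omega,\ \omega(\tilde V)>K^6\}\le K^{-6}K^3K^2=1/K.$$

Now fix $\tilde V=v$ with $\omega(v)\le K^6$. Let $\Delta'$ be an independent copy of $\Delta$, built from $U'^1,\dots,U'^{32}$. Then $\langle\Delta,\Delta'\rangle$ is the average, over the 32 cyclic shifts $s$, of $\frac1{32}\sum_i\langle U^i-c,U'^{\,i+s}-c\rangle$. Each of these sums has independent terms. Two applications of Jensen's inequality give
$$Ee^{\langle\Delta,\Delta'\rangle}\le\big\{Ee^{\langle U^1-c,\,U'^1-c\rangle/32}\big\}^{32}\le\omega(v)^{32}\le K^{192}.$$
The left side is the second moment under $\gamma$ of the likelihood ratio of $Z-\Delta$. Since $\gamma(\ell_V>K^{198})\le K^{-198}$, the Cauchy–Schwarz inequality yields $P\{\ell_V(Z-\Delta)>K^{198}\}\le K^{-3}$. Combining this with (b) and the bound on $\omega$,
$$Q\{\Omega,\ \ell_V(Y-\Delta)>K^{198}\}\le2/K.\tag{S6}$$

**Step 5: the fourth factor.** The vector $D$ is a function of $\mathbf U=(U,U^1,\dots,U^{32})$, and $x$ is a function of $\mathbf V=(V,\tilde V)$. Let $Q_1,Q_2$ be the $Q$-laws of $\mathbf U,\mathbf V$, with densities $q_1,q_2$ relative to $\mu^{33},\nu^2$. Under $Q$,
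$$D=\tfrac1{32}\textstyle\sum_i\{(U+\tilde V)-(U^i+\tilde V)\},\qquad x=E_Q\{(U+V)-(U+\tilde V)+(U^1+\tilde V)\mid\mathbf V\}.$$
Each sum in parentheses has the law of $S$ restricted to $\Gamma$. Apply these representations on two separate copies of the space. For each $i$ the inner product expands into six terms, so Jensen's inequality and Lemma 1 give
$$\iint e^{|\langle D,x\rangle|/24}\,dQ_1\,dQ_2\le K^4.$$
The events $q_1<1/K$ and $q_2<1/K$ each have $Q$-measure at most $1/K$. Outside them, (c) bounds the joint law of $(\mathbf U,\mathbf V)$ on $\Omega$ by $K^{35}Q_1\otimes Q_2$. Therefore
$$Q(\Omega,\ |\langle D,x\rangle|>960\log K)\le2/K+K^{35}K^4K^{-40}=3/K.\tag{S7}$$
Together, (S4)–(S7) show that $Q\{\Omega,\ R(a)>K^{1163}\}\le7/K$.

**Step 6: unconditioned anchors.** Let $\pi=P\{R(a_1)\le K^{1163}\mid U,V,Z\}$, and let $\mathcal B=\{L(Y)\le K,\ \pi<K^{-33}\}$. On $\Omega$ we have $\mu_{\tilde V}^{32}\le K^{32}\mu^{32}$. Hence
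$$Q\{\mathcal B\cap\Omega,\ R(a)\le K^{1163}\}\le1/K.$$
Adding the bounds from Lemma 1, Step 1 and Step 5 gives $P(\mathcal B)\le(1+3+2+7)/K=13/K$. When $\pi\ge K^{-33}$, all $K^{34}$ anchors fail with probability at most $e^{-K}\le1/K$. ∎

### S3 From independent halves to the full prior

We return to model (1), writing $P=P_1$. Let $H_j=(X_0,\dots,X_j)$ be the history, and let $h_j(y)=E\{\varphi(y-S)\mid H_j\}$ be the conditional density of $Y$. For given $y$ and anchors, call a full history *good* if, for every $j=1,\dots,J$,
$$h_j(y)\le K^{3502}f(y)\max_{l\le m}\frac{\varphi(y-V_{j-1}-a_{j-1,l})}{f_{V_{j-1}}(y-a_{j-1,l})}.\tag{S8}$$

**Lemma 3.** *If $K\ge W$, the probability that $L\le K$ and the true history is not good for $y=Y$ is at most $25J/K$.*

*Proof.* The Markov property and Assumption 1 give $\mathcal D(H_j,U_j+Z)\le\mathcal D(H_j,U_j)\le K$. Let $P^{(j)}$ make $H_j$, $U_j$, $Z$ and the anchors independent, with unchanged marginals and $Y=V_j+U_j+Z$. The density of $P$ relative to $P^{(j)}$ has $P$-mean at most $K$. So for events $\mathcal A$ determined by these variables,
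$$P(\mathcal A)\le1/K+K^2P^{(j)}(\mathcal A).\tag{S9}$$
Put $\bar h_j(y)=f_{U_j}(y-V_j)$. The ratio $h_j(Y)/\bar h_j(Y)$ has mean $\mathcal D(H_j,U_j+Z)$, so
$$P\{h_j(Y)>K^2\bar h_j(Y)\}\le1/K.\tag{S10}$$

We first control one step of the simulator. Under $P^{(j)}$, let $q$ be the density of $Y$ given $H_{j-1}$, and let $q^*$ be its density given $(H_{j-1},U_j)$. Set
$$\tau'=\frac{\bar h_j(Y)\,q^*(Y)}{q(Y)\,\varphi(Z)}.$$
Given $H_{j-1}$, the quantities $\bar h_j(y)$ and $q^*(y)$ are independent under $P^{(j)}$, and each has mean $q(y)$. Hence $\tau'$ has $P^{(j)}$-mean $\int q=1$.

Choose a unit vector $u$ with $G_j\in\mathbb Ru$. Let $r$ be the $P^{(j)}$-density of $\langle Y,u\rangle$ given $(H_{j-1},U_j)$. The components of $Y$ orthogonal to $u$ do not involve $\beta_j$, so $\varphi(Z)/q^*(Y)\le1/r(\langle Y,u\rangle)$. Also,
$$P^{(j)}\{|\langle Y,u\rangle|\le K,\ r(\langle Y,u\rangle)<K^{-4}\}\le2K^{-3},\qquad P^{(j)}(\tau'>K^3)\le K^{-3}.$$
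By (S9),
$$P\{|\langle Y,u\rangle|\le K,\ \bar h_j(Y)>K^7q(Y)\}\le4/K.$$
Next, (S1) and Chebyshev's inequality give $P(L\le K,\ |\langle Y,u\rangle|>K)\le1/K$. By (S2), $P\{q(Y)>Kh_{j-1}(Y)\}\le1/K$. With (S10), we obtain
$$P\{L\le K,\ h_j(Y)>K^{10}h_{j-1}(Y)\}\le7/K.\tag{S11}$$

Now let $L'$ be the likelihood ratio of $Y$ under $P^{(j-1)}$. By (S1), $P(L\le K,\ L'>K^3)\le1/K$. Apply Lemma 2 under $P^{(j-1)}$ with $K^3$ in place of $K$, noting that $m=(K^3)^{34}$, and transfer the bound by (S9). Outside an event of $P$-probability $15/K$, the inequality $L'\le K^3$ implies
$$\bar h_{j-1}(Y)\le K^{3489}\varphi(Y)\max_l\frac{\varphi(Y-V_{j-1}-a_{j-1,l})}{f_{V_{j-1}}(Y-a_{j-1,l})}.$$
Finally, each of $h_{j-1}(Y)\le K^2\bar h_{j-1}(Y)$ and $\varphi(Y)\le Kf(Y)$ fails with probability at most $1/K$. Multiplying these inequalities and using (S11) proves (S8) on $\{L\le K\}$, outside probability $(7+1+15+2)/K$. Sum over $j$. ∎

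### S4 Accuracy of the filter

**Lemma 4.** *We have $E(\hat L\mid Y)=L$. If $K\ge W$, then $E_1[\,|\hat L/L-1|;\ L\le K]\le56J/K$.*

*Proof.* Fix $Y=y$ and the anchors, and regard each particle as carrying its history. Let $\nu_j$ be the weighted empirical measure after step $j$. The selection probability $w_ig_i$ and the new weight $1/(Ng_i)$ give, for any bounded function $F$ of $H_j$,
$$E\{\nu_j(F)\mid\text{steps before }j\}=\nu_{j-1}\{E(F\mid H_{j-1})\}.$$
Consequently $\hat L$ has mean $L(y)$, and the normalizer $\hat z_l$ at step $j$ has mean $f_{V_{j-1}}(y-a_{j-1,l})$. Let $\mathcal A_j$ be the event that all $m$ normalizers at step $j$ are at most $mK$ times their means. This event is determined before the resampling at step $j$, and it fails with probability at most $1/K$.

Define $F_j=E\{\varphi(y-S)1_{\rm good}\mid H_j\}$ and $\zeta_j=\nu_j(F_j)$. Then $\zeta_j$ is a martingale. It starts at $\zeta_0=(1-\delta)f(y)$, where $\delta$ is the posterior probability that the history is not good.

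We have $F_j\le h_j(y)$, and $F_j=0$ unless (S8) holds at index $j$. On $\mathcal A_j$, (2) therefore shows that any child of particle $i$ satisfies
$$F_j\le K^{3502}\,m^2K\,f(y)\,g_i=NK^{-3}f(y)\,g_i.$$
On this event, the conditional variance of $\zeta_j$ is at most
$$\frac1N\sum_i\frac{w_i}{g_i}E(F_j^2\mid H_{j-1}^i)\le K^{-3}f(y)\,\zeta_{j-1}.$$
Thus $\sum_j1_{\mathcal A_j}(\zeta_j-\zeta_{j-1})$ has second moment at most $Jf(y)^2/K^3$. By Chebyshev's inequality and a union bound over the $\mathcal A_j$, with probability at least $1-2J/K$,
$$\hat L/L\ge\zeta_J/f(y)\ge1-\delta-1/K.$$
Unbiasedness now gives
$$E|\hat L/L-1|=2E(1-\hat L/L)_+\le2\delta+6J/K.$$
Average over $Y$ and the anchors. Lemma 3 states that $E_1(\delta;\ L\le K)\le25J/K$. ∎

### S5 Proof of Theorem 1

The running time follows from (4). Each $\hat L_t$ has null mean one, as does $\|Y\|^2/n$, so $E_0\hat E\le1$.

Put $A=2TM/\theta$, so that $M\le A\le K$. We use the inequality $|(a\wedge M)/(b\wedge M)-1|\le|a/b-1|$, and the identity $E_1(F/L)=E_0F$ for any nonnegative statistic $F$. With Lemma 4, they give
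$$E_1\Big[\Big|\frac{\hat E}{L\wedge M}-1\Big|;\ L\le A\Big]\le\frac{56J}K+4\theta\le5\theta.\tag{S12}$$

To treat $L>A$, let $L_t$ be the Bayes factor of $Y_t$. It is also the likelihood ratio of $(D_1,\dots,D_t)$, with $L_0=1$ and $L_T=L$. As a function of $D_t$, the ratio $L_t/L_{t-1}$ has $\gamma$-mean one. The Cauchy–Schwarz inequality gives
$$E_1\{(L_t/L_{t-1})^{1/2}\mid S,D_1,\dots,D_{t-1}\}\le e^{\|S\|^2/(2T)},$$
which is less than 2 when $\|S\|^2\le T$. By Markov's inequality, Lemma 4 and (4), each of the following events has probability at most $\theta$:

1. $\|Z\|^2>n/\theta$;
2. $\|S\|^2\le T$ and $L_t/L_{t-1}>(2T/\theta)^2$ for some $t$;
3. $L_t\le K$ and $\hat L_t<L_t/2$ for some $t$.

Suppose that none of them occurs and that $L>A$. If $\|S\|^2>T$, then $\|Y\|\ge\sqrt T-\sqrt{n/\theta}\ge\sqrt{nM/\theta}$, so $\hat E=M$. Otherwise, let $t$ be the first index with $L_t>A$. Then $L_t\le A(2T/\theta)^2\le K$. Hence $\theta\hat L_t/T\ge\theta A/(2T)=M$, and again $\hat E=M$.

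On $\{L>A\}$ the relative error is at most one, so this event contributes at most $3\theta$. Adding (S12) gives $8\theta=1/M$. ∎

### S6 Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Under $H_0$ the $B+1$ statistics are exchangeable, which proves validity.

Let $u$ be the conditional probability that an independent null statistic outranks the observed one, given the observed statistic and its tie-breaker. Then $u$ is uniform under $H_0$. Put $\alpha'=(1-\varepsilon/4)\alpha$ and $\psi_0=1\{u\le\alpha'\}$. There is $c\ge0$ such that $\psi_0=1$ when $\hat E>c$ and $\psi_0=0$ when $\hat E<c$. Since $E_0\hat E\le1$, we have $c\le1/\alpha'\le M/2$.

For any level-$\alpha$ test $\psi$, put $\psi'=(1-\varepsilon/4)\psi$. Then $E_0\psi'\le E_0\psi_0$, so
$$E_1(\psi'-\psi_0)\le E_0\{(\psi'-\psi_0)(L-c)\}.$$
Pointwise, $(\psi'-\psi_0)(\hat E-c)\le0$. On $\{L\le M\}$ the integrand is therefore at most $|L-\hat E|$. On $\{L>M\}$ it is at most $L\,1\{\hat E\le M/2\}\le2L|\hat E/M-1|$. By (5),
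$$E_1(\psi'-\psi_0)\le2/M=\varepsilon/4.$$

Given $u$, the number of null statistics that outrank the observed one is binomial with parameters $B$ and $u$. If $u\le\alpha'$ and $\hat p>\alpha$, this number exceeds its mean by at least $\alpha\varepsilon B/4-1\ge\alpha\varepsilon B/8$. Chebyshev's inequality bounds the probability of this by $64/(\alpha\varepsilon^2B)\le\varepsilon/4$. Hence $P_1(\hat p\le\alpha)\ge E_1\psi-3\varepsilon/4$. ∎

*Proof of Theorem 3.* Assume $d\ge2$, and let $v^*$ be the supremum in the statement. A mixture $\sum_k\lambda_k\Pi_k$ is simulated by drawing $k$ at the first step and keeping it in the state. The law of its future effects is at least $\lambda_k$ times their law under $\Pi_k$. Component $k$ therefore contributes at most $W$ to $\mathcal D$, and the mixture has memory at most $dW$. Theorem 2 with accuracy $\varepsilon/4$ gives a level-$\alpha$ test $\psi_\lambda$ with
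$$\textstyle\sum_k\lambda_k(E_{\Pi_k}\psi_\lambda-\eta_k)\ge v^*-\varepsilon/4.$$

We solve the resulting game by exponential weights, as in Freund and Schapire (1999). For any loss vectors $\ell^1,\dots,\ell^R\in[-1,1]^d$, that algorithm chooses each $\lambda^s$ from the earlier losses and guarantees
$$\frac1R\sum_s\langle\lambda^s,\ell^s\rangle\le\min_k\frac1R\sum_s\ell^s_k+\sqrt{2\log d/R}$$
(Cesa-Bianchi and Lugosi, 2006, Theorem 2.2, rescaled).

Take $R=\lceil32\varepsilon^{-2}\log d\rceil$, and let $\ell^s_k$ be a simulation estimate of $E_{\Pi_k}\psi_{\lambda^s}-\eta_k$. By Chebyshev's inequality, polynomially many simulations make all these estimates accurate to $\varepsilon/8$ with probability at least $1-\varepsilon/4$. On that event,
$$\min_k\frac1R\sum_s(E_{\Pi_k}\psi_{\lambda^s}-\eta_k)\ge v^*-3\varepsilon/4.$$
The left side is always at least $v^*-1$. Let $\hat\psi$ apply $\psi_{\lambda^s}$ for a uniformly chosen $s$. This choice is independent of the data, so the level is $\alpha$. Averaging over the simulations gives the stated bound. ∎

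### S7 Proofs of Theorems 4 and 5

*Proof of Theorem 4.* In this proof put $K=5M^2$ and $\eta=(\log K/n)^{1/2}$. The hypothesis lets us take $\eta$ below any fixed constant.

Let $\mathsf P$ project onto a subspace of dimension $k=\lfloor n/2\rfloor$ that contains the columns of $G$. The event
$$\mathcal F=\big\{\|\mathsf PY\|^2/k>(1+C\eta)\|Y-\mathsf PY\|^2/(n-k)\big\}$$
depends only on $\Theta$. We use the bound $P(|\chi^2_k-k|>2\sqrt{kx}+2x)\le2e^{-x}$ of Laurent and Massart (2000). It gives $P_0(\mathcal F)\le1/K$ for a suitable $C$. Under $H_1$, the residual $Y-\mathsf PY$ has its null law, and $\|Y\|$ is stochastically at least $\|Z\|$. Thus, outside probability $2/K$, the event $\mathcal F^c$ implies
$$\big|\|Y\|-\sqrt n\big|\le C\sqrt{\log K}\le\sqrt n/2.$$

Given $(S,\Theta)$, the density of $r=\|Y\|$ is proportional to $r^{n-1}e^{-r^2/2+r\langle S,\Theta\rangle}$. The second derivative of its logarithm is at most $-1$ everywhere, and at least $-17$ for $r\ge\sqrt n/4$. At any $r\ge\sqrt n/2$, integrating over a unit interval on the uphill side shows that the density is at most $e^9$. This bound persists after averaging over $S$ given $\Theta$. For the same $r$, the curvature bounds show that the null density is at least
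$$(2\pi)^{-1/2}\exp\{-17(r-\sqrt{n-1})^2/2\}.$$
The ratio of these two conditional densities is $L/L^\circ$. So for an absolute constant $C_1\ge1$, the event $\mathcal E=\{L\le K^{C_1}L^\circ\}$ satisfies $P_1(\mathcal F^c\cap\mathcal E^c)\le2/K$.

Take $\hat E$ from Theorem 1 with parameter $M'=K^{C_1+1}$, and put
$$e(\Theta)=E_0(\hat E\mid\Theta)=E_1(\hat EL^\circ/L\mid\Theta),\qquad \bar L=L^\circ\wedge M.$$
On $\mathcal E$ we have $(L\wedge M')L^\circ/L\ge\bar L$. By (5) and Jensen's inequality,
$$E_1\{(1-e/\bar L)_+;\ \mathcal F^c\}\le3/K$$
and
$$E_1\{(e\wedge M)/\bar L-1\}_+\le E_0(e-L^\circ)_+\le E_0(\hat E-L)_+\le1/K.$$

Let $\hat e$ average $\lceil(M'K)^2\rceil$ independent evaluations of $\hat E$ at $r\Theta$, each with a fresh $r\sim\chi_n$. Given $\Theta$, it is unbiased for $e$, with mean absolute error at most $1/K$. Since $E_1(1/\bar L)\le2$, we have $E_1(|\hat e-e|/\bar L)\le2/K$.

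Define $\hat E^\circ=M$ on $\mathcal F$, and $\hat E^\circ=(1-M/K)(\hat e\wedge M)$ otherwise. Then $E_0\hat E^\circ\le1$. The event $\mathcal F$ contributes at most $E_1(M/L^\circ;\mathcal F)\le M/K$ to the relative error. The factor $1-M/K$ contributes at most $M/K$. In total,
$$E_1|\hat E^\circ/\bar L-1|\le(2M+6)/K\le1/M.$$
Section S6 uses only (5), the range $[0,M]$ and the ability to simulate data, so it applies to $\Theta$. ∎

*Proof of Theorem 5.* Let $G=\lambda I_J$ with $J\lambda^2=8\log W$. For each list of $W$ vectors in $\{-1,1\}^J$, let the prior be uniform on the list. The simulator draws a vector at its first step and stores it in the state. Assumption 1 holds, and only calls from $X_0$ reveal anything about the list.

Consider the test that rejects when $\langle b,Y\rangle/\sqrt J>2\sqrt{\log W}$ for some listed $b$. Its size is at most $1/W$. Its power tends to one uniformly, because the true vector gives a statistic with mean $\sqrt{8\log W}$ and variance one.

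Now draw the entries of the list independently and uniformly, and give the procedure $q$ prior draws in advance. With probability at least $1-q/W$, the index of the true vector is not among those drawn. In that case $\beta$ is uniform on $\{-1,1\}^J$ and independent of the draws. The chi-square divergence of the resulting law of $Y$ from $\gamma$ is
$$\cosh(\lambda^2)^J-1\le\exp(32\log^2W/J)-1\to0.$$
The power averaged over lists is therefore at most $\alpha+q/W+o(1)$, and the same bound holds for some list. ∎
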